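\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\on}[2]{\|#1\|_{(#2)}}

\title{Idempotent convolution operators and the limit of Bass' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bass' trace conjecture has recently been proved for group rings and for $\ell^1$ group algebras. We show that the exponent $1$ cannot be improved. There is a two-generator group with a single idempotent that lies in the $\ell^p$ convolution algebra for every $1<p<\infty$, and whose Hattori--Stallings trace is nonzero at infinitely many central elements of infinite order.
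\end{abstract}

\maketitle

\subsection*{Preface}

Berrick, Chatterji and Mislin approached Bass' conjecture from two sides. In \cite{BCM2} they turned it into a statement about fixed points of homotopy idempotents on manifolds. In \cite{BCM1} they strengthened it to a statement about the Banach algebra $\ell^1(G)$. Both statements became theorems in 2026. This leaves the question of how much analysis the conjecture can bear: does it reflect a general rigidity of idempotent convolution operators, or does it depend on absolute summability? On the scale of $\ell^p$ spaces we give a complete answer.

\subsection*{Acknowledgement}

The construction owes several ideas to OpenAI's counterexamples to the reduced Baum--Connes conjecture. The use of error-correcting codes to mark embedded expanders comes from \cite{OAI3}; see also Yu \cite{Yu}. A tower of expanders whose randomly sampled voltages reproduce a projection depending on a Fourier variable appears in \cite{OAI4}, as does the ordering of the translates of the tower from a root. These works build on Higson, Lafforgue and Skandalis \cite{HLS} and on Osajda \cite{Os}, whose labelling argument we also adapt.

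\section{Introduction}

Let $G$ be a discrete group. The Hattori--Stallings trace of an idempotent matrix over $\C G$ has one component for each conjugacy class of $G$. In its complex form, the conjecture of Bass \cite{B} says that the components at elements of infinite order vanish. OpenAI proved this in \cite{OAI1}, and in \cite{OAI2} proved the $\ell^1$ version formulated in \cite{BCM1}.

The algebra $\ell^1(G)$ is the first member of a scale. For $1\le p<\infty$, let $\PF_p(G)$ be the norm closure of $\C G$ acting by convolution on $\ell^p(G)$. Then $\PF_1(G)=\ell^1(G)$ and $\PF_2(G)=C^*_r(G)$. The component $\tau_\cc$ of the trace at a \emph{finite} conjugacy class $\cc$ is continuous on each of these algebras, so for such classes Bass' assertion makes sense for every $p$. Our main result is that one idempotent violates it for all $p>1$ at once.

\begin{thm}\label{main}
There are a two-generator group $G$, a central element $z\in G$ of infinite order, and a function $P\colon G\to\C$ with the following properties.
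\begin{itemize}
\item[\rm(a)] For every $1<p<\infty$, convolution by $P$ is an idempotent in $\PF_p(G)$.
\item[\rm(b)] For some rational $c>0$ and all odd integers $k$,
\[
\tau_{z^k}(P)=-\frac{c}{\pi^2k^2}.
\]
\end{itemize}
\end{thm}

Together with \cite{OAI2}, this determines the range of validity of the conjecture.

\begin{thm}\label{sharp}
Let $1\le p<\infty$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] $p=1$.
\item[\rm(b)] For every group $G$ and every finite conjugacy class $\cc$ of elements of infinite order, $\tau_\cc$ vanishes on $K_0(\PF_p(G))$.
\item[\rm(c)] For every group $G$ and every $x\in K_0(\PF_p(G))$, only finitely many finite conjugacy classes $\cc$ have $\tau_\cc(x)\ne0$.
\item[\rm(d)] For every group $G$, the map $K_0(\ell^1(G))\to K_0(\PF_p(G))$ is rationally surjective.
\end{itemize}
\end{thm}

For many groups the $K$--theory of $\PF_p(G)$ does not depend on $p$; see Liao and Yu \cite{LY}. At $p=2$, projections with exotic trace \emph{at the identity} were found in \cite{OAI3,OAI4,Yu}. Interpolation carries any projection of $C^*_r(G)$, up to equivalence, to $\PF_p(G)$ for $p$ near $2$. It gives nothing near $p=1$, which is where Theorem~\ref{main} has its content.

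Two new ingredients are needed. The first, in Section~\ref{sec:model}, is an infinite idempotent matrix that imitates carrying in binary addition. Its entries are uniformly bounded in $\ell^1$, yet its trace is a non-constant function of a central variable. The second is the use of finite subgroups \emph{in free position} to mark vertices of expanders. Their averaging operators are almost disjointly supported on every $\ell^p$ with $p>1$ (Lemma~\ref{free}), and this is what fails at $p=1$. The graph that carries the matrix is built in Section~\ref{sec:tower} and placed in a Cayley graph in Section~\ref{sec:copies}. The group is defined in Section~\ref{sec:group}. Sections~\ref{sec:gap} and~\ref{sec:lp} contain the estimates on $\ell^2$ and $\ell^p$, and the theorems are deduced in Sections~\ref{sec:pf1} and~\ref{sec:pf2}. The proof of Theorem~\ref{main} does not depend on the 2026 preprints cited above.

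\section{Review of traces and convolution algebras}\label{sec:review}

For a function $x$ on $G$ we write $\on{x}{p}$ for the norm of left convolution by $x$ on $\ell^p(G)$. Thus $\on{x}{1}$ is the $\ell^1$ norm, and it dominates all the others. An element of $\PF_p(G)$ is convolution by a function $x$ with $|x(g)|\le\on{x}{p}$. Hence
\[
\tau_\cc(x)=\sum_{g\in\cc}x(g)
\]
is a continuous trace on $\PF_p(G)$ when the class $\cc$ is finite, and on $\ell^1(G)$ for every $\cc$. For central $g$ we write $\tau_g$.

\begin{Theorem}[OpenAI {\cite[Theorem 1.1]{OAI2}}]\label{l1}
Let $G$ be any group and $x\in K_0(\ell^1(G))$. Then $\tau_\cc(x)\neq0$ for only finitely many conjugacy classes $\cc$, all consisting of elements of finite order.
\end{Theorem}

Let $\PF(G)$ be the set of functions that lie in $\PF_p(G)$ for all $1<p<\infty$. It is an algebra under convolution. It is closed under $x^*(g)=\overline{x(g^{-1})}$, because $\on{x^*}{p}=\on{x}{p'}$ for the conjugate exponent $p'$. An inclusion of groups preserves all the norms, so it induces an inclusion of these algebras.

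\begin{Lemma}\label{interp}
Suppose that $x_k\in\ell^1(G)$, that $\on{x_k-x}{2}\to0$, and that $\sup_k\on{x_k}{q}<\infty$ for each $1<q<\infty$. Then $x\in\PF(G)$.
\end{Lemma}

\begin{proof}
Given $p\ne2$, choose $q$ with $p$ strictly between $2$ and $q$. By the Riesz--Thorin theorem, $(x_k)$ is a Cauchy sequence in $\PF_p(G)$. Its limit is $x$, since convergence in either norm implies pointwise convergence.
\end{proof}

For a finite subgroup $K$, put $e(K)=|K|^{-1}\sum_{k\in K}k$. We identify a subset of $G$ with multiplication by its characteristic function, and write $q^*=\max(q,q')$. The next lemma uses the familiar partition of a free product by first letters, as in Powers \cite{Po}.

\begin{Lemma}\label{free}
Let $K_t$ $(t\in\cT)$ be finite subgroups of $G$ that generate their free product, and let $1<q<\infty$.
\begin{itemize}
\item[\rm(a)] There are disjoint sets $\Omega_t\subseteq G$ such that $(1-\Omega_t)e(K_t)$ and $e(K_t)(1-\Omega_t)$ have norm at most $|K_t|^{-1/q^*}$ on $\ell^q(G)$.
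\item[\rm(b)] Let $x=\sum e(K_s)x_{st}e(K_t)$ be a finite sum, where the matrix $(\on{x_{st}}{1})$ has row and column sums at most $c$. Then $\on{x}{q}\le c(1+\kappa)^2$, where $\kappa=\sum_t|K_t|^{-1/q^*}$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Let $F$ be the free product, and choose representatives $g$ for the cosets $Fg$. Let $\Omega_t$ consist of the elements $fg$ for which the reduced word $f$ begins in $K_t$. Each right coset of $K_t$ has exactly one point outside $\Omega_t$, and $e(K_t)$ averages over these cosets. So the two norms are $|K_t|^{-1/q}$ and $|K_t|^{-1/q'}$.

(b) The map $\xi\mapsto(e(K_t)\xi)_t$ into the $\ell^q$ sum of copies of $\ell^q(G)$ differs by at most $\kappa$ from the contraction $\xi\mapsto(e(K_t)\Omega_t\xi)_t$. Likewise $(\xi_t)\mapsto\sum e(K_t)\xi_t$ differs by at most $\kappa$ from the contraction $(\xi_t)\mapsto\sum\Omega_te(K_t)\xi_t$. Between these two maps stands the matrix $(x_{st})$, which has norm at most $c$ by Schur's test.
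\end{proof}

\section{An idempotent matrix with non-constant trace}\label{sec:model}

From now on $n_0$ is a sufficiently large power of $2$. The constants $c_0,c_1,\dots$ and those implied by $O(\,\cdot\,)$ are independent of $n_0$.

Let $\Delta$ be the infinite extraspecial $2$--group. It is generated by involutions $\iota,a_1,b_1,a_2,b_2,\dots$, any two of which commute except that $[a_n,b_n]=\iota$. Put
\[
\Lambda=\langle z\rangle\times\Delta,\qquad A_n=\langle\iota,a_1,\dots,a_n\rangle,\qquad A=\textstyle\bigcup_nA_n,
\]
where $z$ has infinite order. Then $A$ is abelian and normal, and $\Delta/\langle\iota\rangle$ is elementary abelian. Let $\psi$ be the character of $A$ with $\psi(\iota)=-1$ and $\psi(a_n)=1$, and let
\[
e_n=2^{-n-1}\sum_{a\in A_n}\psi(a)a .
\]
These projections decrease with $n$. The element $b_{n+1}$ commutes with $e_n$, and $b_{n+1}e_{n+1}b_{n+1}=e_n-e_{n+1}$. So the row $u_n=(u_{n,0},u_{n,1})=(e_{n+1},\,b_{n+1}e_{n+1})$ satisfies
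\begin{equation}\label{halving}
u_nu_n^*=e_n,\qquad u_n^*u_n=\operatorname{diag}(e_{n+1},e_{n+1}).
\end{equation}
We regard elements of $\ell^1(\langle z\rangle)$ as functions of $\theta\in[-\frac12,\frac12]$ by setting $z=e^{2\pi i\theta}$.

Our matrices are indexed by the triples $i=(n,\nu,\epsilon)$ with $n\ge n_0$, $2\le\nu\le n$ and $\epsilon\in\{0,1\}$. We call $n=n(i)$ the \emph{level} of $i$. An ordered pair $(i,j)$ is \emph{admissible} if $n(j)-n(i)\in\{0,1\}$ and $|\nu(i)-\nu(j)|\le2$. An index is the first member of at most $20$ admissible pairs and the second member of at most $20$. The admissible pairs form a connected graph.

\begin{Proposition}\label{model}
There is a matrix $L$ over $\ell^1(\Lambda)$, supported on admissible pairs, with the following properties.
\begin{itemize}
\item[\rm(a)] $L_{ij}=h_{ij}\lambda_{ij}e_{n(j)}$, where $\lambda_{ij}\in\{1,b_{n(i)+1}\}$ and $h_{ij}\in\ell^1(\langle z\rangle)$. In particular
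\begin{equation}\label{corner}
\lambda_{ij}e_{n(j)}=e_{n(i)}\lambda_{ij}e_{n(j)}.
\end{equation}
\item[\rm(b)] $\on{h_{ij}}{1}\le c_0$, and $h_{ij}$ has Lipschitz constant $O(2^{n(i)})$.
\item[\rm(c)] $M=L+L^*$ is idempotent.
\item[\rm(d)] $\sum_i\tau_{z^k}(M_{ii})$ is the $k$th Fourier coefficient of $F(\theta)=2^{-n_0}+2^{-n_0-1}|\theta|$.
\end{itemize}
\end{Proposition}

\begin{proof}
We first ignore $\nu$. Think of level $n$ as two slots, each of size $e_n$. As $|\theta|$ increases, the two slots are filled in turn from level $n+1$, and are then emptied together into one slot of level $n-1$.

Let $\varphi\colon\R\to\R$ satisfy $\varphi(s+1)=\varphi(s)+1$, with $\varphi=0$ on $[-\frac38,\frac38]$ and $\varphi(s)=\sin^2(2\pi(s-\frac38))$ on $[\frac38,\frac58]$. The sets
\[
I=[\tfrac38,\tfrac58]+\Z,\qquad I_0=[\tfrac3{16},\tfrac5{16}]+\Z,\qquad I_1=[\tfrac{11}{16},\tfrac{13}{16}]+\Z
\]
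are disjoint, and $2s\in I$ exactly when $s\in I_0\cup I_1$. Define continuous functions $o_0,o_1$ of period $1$ as follows. Both equal $1-\varphi(s)$ on $[\frac38,\frac58]$. Next, $o_0(s)=\varphi(2s)$ on $[\frac3{16},\frac5{16}]$ and $o_1(s)=\varphi(2s)-1$ on $[\frac{11}{16},\frac{13}{16}]$. Outside $I\cup I_\epsilon$ the function $o_\epsilon$ is locally constant, with value $0$ or $1$. Inspection of each interval gives
\begin{equation}\label{carry}
o_0(2s)=o_1(2s)=1-o_\epsilon(s)\quad(s\in I_\epsilon),\qquad o_0(s)+o_1(s)=1+\varphi(2s)-2\varphi(s).
\end{equation}
Let $v_\epsilon=\sqrt{o_\epsilon(1-o_\epsilon)}$ on $I_\epsilon$, and $v_\epsilon=0$ elsewhere. The four functions $o_\epsilon,v_\epsilon$ are Lipschitz.

Put $s_n=2^{n-n_0-1}|\theta|$. Let $Q(\theta)$ be the self-adjoint matrix over $\C\Delta$ whose nonzero entries are
\[
Q_{(n,\epsilon),(n,\epsilon)}=o_\epsilon(s_n)e_n,\qquad Q_{(n,\epsilon),(n+1,\epsilon')}=v_\epsilon(s_n)u_{n,\epsilon'},
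\]
and the adjoints of the latter. When $s_n\in I_\epsilon$, the indices $(n,\epsilon)$, $(n+1,0)$, $(n+1,1)$ carry the block
\[
\begin{pmatrix}o\,e_n&\sqrt{o(1-o)}\,u_n\\ \sqrt{o(1-o)}\,u_n^*&(1-o)\,u_n^*u_n\end{pmatrix},\qquad o=o_\epsilon(s_n),
\]
which is a projection by \eqref{halving}. These blocks are disjoint, because then $s_{n+1}\in I$. Since $s_{n_0}\le\frac14$ is not in $I$, each remaining diagonal entry is $0$ or $e_n$. So $Q(\theta)$ is a projection. By \eqref{carry}, the sum of the identity coefficients of its diagonal entries telescopes:
\[
\sum_{n\ge n_0}2^{-n-1}\bigl(1+\varphi(s_{n+1})-2\varphi(s_n)\bigr)=2^{-n_0}+\lim_{n}2^{-n}\varphi(s_n)=F(\theta).
\]

The corners of $|\theta|$ prevent a uniform $\ell^1$ bound on the entries of $Q$. We remedy this by a dyadic decomposition. Let $2^{-u}$ be the distance from $\theta$ to $\frac12\Z$, so that $2\le u\le\infty$. Let $\beta(x)=\cos(\pi x/2)$ for $|x|\le1$ and $\beta(x)=0$ otherwise. Put
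\[
\beta_{n,\nu}(\theta)=\beta(\min(u,n)-\nu),\qquad
M_{(n,\nu,\epsilon),(n',\nu',\epsilon')}=\beta_{n,\nu}\,\beta_{n',\nu'}\,Q_{(n,\epsilon),(n',\epsilon')}.
\]
Since $\sum_{\nu=2}^n\beta_{n,\nu}^2=1$, the matrix $M(\theta)$ is a projection with the same trace as $Q(\theta)$. Its entries vanish unless $|n-n'|\le1$ and $|\nu-\nu'|\le2$. Let $L_{ij}$ be $M_{ij}$ if $n(j)=n(i)+1$, $\frac12M_{ij}$ if $n(j)=n(i)$, and $0$ otherwise. Everything is now clear except the bound $c_0$.

Let $h$ be a function on the circle with $|h|\le1$, Lipschitz constant $O(R)$ and support of measure $O(1/R)$, where $R\ge1$. Cauchy--Schwarz, applied to the frequencies below and above $R$, gives
\begin{equation}\label{carlson}
\sum_k|\hat h(k)|=O\bigl(R^{1/2}\|h\|_{L^2}+R^{-1/2}\|h'\|_{L^2}\bigr)=O(1).
\end{equation}
For $i=(n,\nu,\epsilon)$, a nonzero $h_{ij}$ has the form $B(\theta)g(s_n)$. Here $g$ is one of our four periodic functions, and $B$ satisfies the hypotheses of \eqref{carlson} with $R=2^\nu$. If $n=n_0$ or $\nu=n$, then so does $h_{ij}$. Otherwise $N=2^{n-n_0-1}$ is an integer and $B$ vanishes on $\frac12\Z$. Let $B_\pm$ be the restrictions of $B$ to the two half circles, extended by zero. Then
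\[
h_{ij}(\theta)=B_+(\theta)g(N\theta)+B_-(\theta)g(-N\theta).
\]
Now \eqref{carlson} applies to $B_\pm$ and to $g$, and replacing $\theta$ by $\pm N\theta$ does not change the $\ell^1$ norm.
\end{proof}

\section{A tower of expanders}\label{sec:tower}

Put $d=402$. For each $n\ge n_0$, the prime number theorem for progressions gives a prime $r\equiv1\pmod{1604}$ in $[n,2n]$. By Lubotzky, Phillips and Sarnak \cite{LPS}, there is a connected $d$--regular graph with $r(r^2-1)/2$ vertices and girth at least $2\log_{401}r$, all of whose eigenvalues other than $d$ have modulus at most $2\sqrt{401}<d/10$. For each index $i$ of level $n$ take a copy of this graph. We call it a \emph{layer} and write $V_i$ for its vertex set, so that $n^3/3\le|V_i|\le4n^3$. Its vertices $y$ have level $n(y)=n$. For every function $\eta$ from $V_i$ to a Hilbert space,
\begin{equation}\label{expand}
\Bigl|\frac1d\sum_{y\to y'}\langle\eta(y),\eta(y')\rangle\Bigr|\le\frac1{10}\sum_y\|\eta(y)\|^2+\frac1{|V_i|}\Bigl\|\sum_y\eta(y)\Bigr\|^2,
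\end{equation}
where the first sum is over the oriented edges of the layer.

Put $\rho(n)=\lfloor\frac1{10}\log_{403}n\rfloor$ and $\ell(n)=\lfloor\rho(n)/20\rfloor$. For each admissible pair $(i,j)$, with $n=n(i)$, we add $\lfloor n^3/1000\rfloor$ edges directed from $V_j$ to $V_i$, called \emph{links}. We add the links one at a time. Each joins two vertices that lie on no earlier link and are more than $4\rho(n)$ apart in the graph built so far. This is possible: all degrees are at most $403$, so a ball of radius $4\rho(n)$ has at most $2n^{2/5}$ vertices, while more than half of each layer is never used.

The result is a connected graph $Y$. Let $B(y)$ be the subgraph spanned by the ball of radius $\rho(n(y))$ about $y$.

\begin{Lemma}\label{balls}
If $n(y)=n$, then $B(y)$ is a tree with at most $2n^{1/10}$ vertices, all with levels in $[n/2,2n]$.
\end{Lemma}

\begin{proof}
The size and the levels are clear, since an edge changes the level by at most one. If $B(y)$ were not a tree, it would contain a cycle of length at most $2\rho(n)+1$. By the girth of the layers this cycle contains a link. The last of its links to be added joined vertices more than $4\rho(n)-4$ apart, a contradiction.
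\end{proof}

Next we sample the entries of $L$ along the links.

\begin{Lemma}\label{sample}
For some constant $c_1$, each link $e$ can be given a weight $w_e\in\{0,\pm c_1,\pm\sqrt{-1}\,c_1\}$ and an integer $k_e$ so that the functions
\[
h'_{ij}=(|V_i||V_j|)^{-1/2}\sum_{e\colon V_j\to V_i}w_ez^{k_e}
\]
satisfy $\on{h'_{ij}}{1}\le c_1$ and $\sup_\theta|h_{ij}-h'_{ij}|=O(n(i)^{-1/2})$.
\end{Lemma}

\begin{proof}
Let $n=n(i)$ and $N=\lfloor n^3/1000\rfloor$. The number $\gamma=N(|V_i||V_j|)^{-1/2}$ is at most $1$ and is bounded away from zero. Let $\tilde h$ be the Fej\'er mean of order $4^n$ of $h_{ij}/\gamma$. It is uniformly within $O(n2^{-n})$ of $h_{ij}/\gamma$, and it has bounded $\ell^1$ norm. So, for suitable $c_1$, it is the expectation of a random monomial $wz^k$ with $w$ as stated and $|k|\le4^n$.

Take $N$ independent samples. By Hoeffding's inequality \cite{Ho}, at a given $\theta$ their mean differs from $\tilde h$ by more than $n^{-1/2}$ with probability at most $4\exp(-c_2n^2)$. Hence some outcome is within $n^{-1/2}$ of $\tilde h$ at $8^n$ equally spaced points. Both functions have derivative $O(4^n)$, and the lemma follows.
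\end{proof}

We give a link $e$ from $V_j$ to $V_i$ the \emph{voltage} $\lambda_e=z^{k_e}\lambda_{ij}\in\Lambda$, and its reverse the voltage $\lambda_e^{-1}$. Edges of layers have voltage $1$. Put $L'_{ij}=h'_{ij}\lambda_{ij}e_{n(j)}$.

\begin{Lemma}\label{colour}
The vertices of $Y$ can be coloured, with a number of colours independent of $n_0$, so that the following hold.
\begin{itemize}
\item[\rm(a)] Vertices at distance $1$ or $2$ have different colours.
\item[\rm(b)] No two distinct reduced paths of length $\ell(n)$, one of which starts at level $n$, have the same sequence of colours.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose a colouring with property (a), called the base colouring. Two paths with the same base colours that are at the same vertex at some time must coincide. We refine this colouring by the method of \cite{Os}.

We use the following form of the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}. Suppose that each of finitely many events $E$ depends on $|E|$ members of a family of independent variables. If for each variable the sum of $2^{|E|}\Pr(E)$ over the events involving it is at most $\frac12$, then with positive probability no event occurs. (Take $2^{|E|}\Pr(E)$ as the weights in the general form.)

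For $2^k\ge n_0$, let $Y^k$ be the subgraph spanned by the levels in $[2^{k-1},2^{k+2})$, and let $\ell_k=\ell(2^k)$. Then $Y^k$ has $O(2^{5k})$ vertices and $c_3k\le\ell_k\le k$ for some $c_3>0$. Reduced paths of length at most $\ell_k$ in $Y^k$ are simple. Fix a residue class modulo $4$. The graphs $Y^k$ with $k$ in this class are disjoint, and no edge joins two of them. We colour them in increasing order with $\kappa$ new colours, and give all other vertices a blank colour.

Colour $Y^k$ independently and uniformly. For $j\le k$ in our class, consider two distinct reduced paths of length $\ell_j$ with the same base colours, one in $Y^j$ and one in $Y^k$. The corresponding bad event is that they also have the same new colours. It requires each of the $\ell_j+1$ distinct vertices of the second path to agree with some other vertex, so its probability is at most $\kappa^{-\ell_j/2}$. It involves at most $2\ell_j+2$ variables.

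A given vertex is involved in at most $c_4^{\,j}$ events of type $j$. For $j=k$ this bounds the total number of events. For $j<k$ the event is determined by the path in $Y^j$ and the position of the given vertex on the second path. For a large constant $\kappa$ we have $\sum_jc_4^{\,j}4^{\ell_j+1}\kappa^{-\ell_j/2}\le\frac12$, so all bad events can be avoided.

Combine the base colouring with the four new ones. Consider a reduced path of length $\ell(n)$ starting at level $n\in[2^k,2^{k+1})$. It lies in $Y^k$. A path with the same colours lies in some $Y^j$ with $j\equiv k\pmod 4$. Their initial segments of length $\min(\ell_j,\ell_k)$ coincide, and so the paths coincide.
\end{proof}

The \emph{label} of an oriented edge records the colours of its initial and terminal vertices, whether it is an edge of a layer, a link or a reversed link, and in the last two cases its weight. The labels that occur form a finite set $S$ of size $O(1)$. Reversal of edges gives an involution $s\mapsto s^{-1}$ of $S$ without fixed points. Let $S_0\subseteq S$ consist of the labels of edges of layers. The edges leaving a vertex $y$ have distinct labels. These labels form the \emph{star} $\sigma(y)\subseteq S$, which has exactly $d$ elements in $S_0$. The \emph{word} of a path with successive labels $s_1,\dots,s_m$ is $s_m\cdots s_1$.

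A \emph{piece} is a reduced path in $Y$ whose word can also be read from a different vertex. By Lemma~\ref{colour}, a piece starting at level $n$ is shorter than $\ell(n)$. Since $\ell(2n)\le\ell(n)+1$, we obtain:
\begin{equation}\label{short}
\text{a concatenation of at most $20$ pieces or edges starting at $y$ stays in the tree $B(y)$.}
\end{equation}

\section{Copies of the tower in a Cayley graph}\label{sec:copies}

Let $H$ be the group generated by $S$, with the words of all closed paths in $Y$ as relators. Its Cayley graph has an edge labelled $s$ from $h$ to $sh$. Fix a vertex $y_0$ of $Y$, and let $h_y\in H$ be the word of any path from $y_0$ to $y$. For each $c\in H$, the rule $y\mapsto h_yc$ maps $Y$ to the Cayley graph and preserves labels.

By \eqref{short}, the labelled graph $Y$ satisfies the graphical small cancellation condition $C(6)$. We use two consequences of this condition, due to Gruber \cite[Lemmas 4.1 and 2.13]{Gr}.
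\begin{itemize}
\item The maps $y\mapsto h_yc$ are injective.
\item Every closed path in the Cayley graph bounds a singular disc diagram whose faces are labelled by simple closed paths of $Y$, and in which the two lifts to $Y$ of each interior edge are distinct. In particular, interior arcs are pieces.
\end{itemize}
We call the images of these maps \emph{copies} of $Y$, and regard them as indexed by $c$. They cover the Cayley graph. A reduced path common to two different copies is a piece.

\begin{Lemma}\label{cycle}
Let $Z_1,\dots,Z_m$ be distinct copies, indexed cyclically, with vertices $x_j\in Z_j\cap Z_{j+1}$. Suppose that no copy meets more than seven of them. Then $x_{j-1}$ is joined to $x_j$ in $Z_j$ by a concatenation of pieces, each lying in some $Z_j\cap Z_k$ with $k\ne j$, and with no $k$ used twice.
\end{Lemma}

\begin{proof}
Choose paths $\gamma_j$ in $Z_j$ from $x_{j-1}$ to $x_j$, and a diagram as above for their concatenation, so that the number of faces is least. Suppose that there is a face. Consider a disc component of the diagram and suppress its vertices of degree two. By Euler's formula, one of its faces has at most five sides. The boundary of this face is a simple closed path in some copy $Z$.

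If an exterior edge of the face belongs to a path $\gamma_j$ with $Z_j=Z$, we can reroute $\gamma_j$ around the rest of the face and delete the face. This contradicts minimality. So every stretch of an exterior side that belongs to a single $\gamma_j$ is a piece. At most seven values of $j$ occur on the face, and they occur in cyclic order along the boundary of the disc. Hence $j$ changes at most seven times within the sides. The boundary of the face is thus a concatenation of at most twelve pieces, contrary to \eqref{short}.

So the closed path is null-homotopic in the Cayley graph. Reduce each $\gamma_j$ and lift to the universal covering tree. There each $\gamma_j$ is a geodesic covered by the others, and meets each of them in an interval. These intervals give the required pieces.
\end{proof}

The case $m=2$ shows that \emph{the intersection of two copies is connected}.

Now choose a \emph{root} $O$. It is either a copy or a single vertex, and in the second case we treat it as an extra copy without edges. Give $O$ depth $0$, and let the \emph{depth} of a copy be its distance from $O$ in the graph in which two copies are adjacent when they meet. For $Z\ne O$, let $U_Z$ be the union of the intersections $Z\cap Z'$ over all $Z'\neq Z$ of depth at most that of $Z$. Choose a vertex of $U_Z$, corresponding to $y\in Y$ say, and let $B_Z\subseteq Z$ be the image of the tree $B(y)$.

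Well-order the copies compatibly with depth. A vertex or edge of $Z$ is \emph{old} in $Z$ if it lies in an earlier copy, and \emph{new} in $Z$ otherwise.

\begin{Lemma}\label{entrance}
Let $Z\ne O$.
\begin{itemize}
\item[\rm(a)] $U_Z\subseteq B_Z$.
\item[\rm(b)] No new edge of $Z$ joins two old vertices, and at most one edge of $Z$ joins a given new vertex to an old one.
\item[\rm(c)] If $Z$ meets two different copies $Z',Z''$ of smaller depth, then $Z\cap Z'\subseteq B_{Z'}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For every copy other than $O$ choose a parent, which meets it and has depth one less. Let $x'\in Z\cap Z'$ and $x''\in Z\cap Z''$, where $Z',Z''\ne Z$ have depth at most that of $Z$. Follow the parents of $Z'$ and $Z''$ up to the first common member of the two chains. Together with $Z$ this gives a cycle of distinct copies; if a root vertex occurs, it serves simply as a junction. Apart from $Z$, the cycle has at most two members of each depth. A copy meets copies of at most three depths, so Lemma~\ref{cycle} applies.

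At most four other members of the cycle meet $Z$. So $x'$ and $x''$ are joined in $Z$ by at most four pieces, each lying in $Z'$, in $Z''$, or in a copy of smaller depth than $Z$. With \eqref{short} this proves (a). It also shows that the old part of $Z$ is connected. The old part and all its neighbouring vertices lie in the tree $B_Z$, and (b) follows.

In (c), $Z'$ and $Z''$ have the same depth, so neither is $O$. At most four other members of the cycle meet $Z'$. So $x'$ is within four pieces, in $Z'$, of a vertex of the parent of $Z'$. That vertex lies in $U_{Z'}$. Thus $x'$ is within eight pieces of the centre of $B_{Z'}$.
\end{proof}

\section{The group}\label{sec:group}

We attach to each vertex of $Y$ finitely many elementary abelian $2$--groups, called its \emph{tags}. The same tag may be attached to many vertices. There are three kinds.

\begin{itemize}
\item[(1)] One group $C$, of order $O(1)$, is attached to every vertex. We take $|C|$ at least $20$ times the number of stars, and assign to the stars $\sigma$ distinct nontrivial characters $\chi_\sigma$ of $C$.

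\item[(2)] Let $m\ge1$. The \emph{$m$--pattern} of $y$ is the function defined on the words of length at most $m$ in $S_0$ that can be read from $y$, reduced or not, which assigns to each word the star of its endpoint. The number $N_m$ of $m$--patterns is finite. Choose a power $\kappa_m$ of $2$ with
\begin{equation}\label{kappa}
2N_m\kappa_m^{-1/m}\le\tfrac13|S|^{-m},
\end{equation}
and then $n_m>n_{m-1}$ with $\log_2(\kappa_1\cdots\kappa_m)\le n_m^{1/10}$. Let $\cT_m$ be the set of $m$--patterns of vertices of level at least $n_m$. For $t\in\cT_m$, a group $K_t$ of order $\kappa_m$ is attached to all such vertices with $m$--pattern $t$.

\item[(3)] For each vertex $y$, a group $K_y$ of rank $\lfloor n(y)^{1/10}\rfloor$ is attached to $y$ alone. We write $\cT_\infty$ for the vertex set of $Y$.
\end{itemize}

The direct sum $K(y)$ of the tags of $y$ has rank at most $3n(y)^{1/10}$. For each $m\le\infty$, at most one $K_t$ with $t\in\cT_m$ is attached to $y$.

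\begin{Lemma}\label{code}
There are homomorphisms $\alpha_y\colon K(y)\to A_{n(y)}$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\psi\circ\alpha_y$ equals $\chi_{\sigma(y)}$ on $C$ and is trivial on the other tags.
\item[\rm(b)] For each $y$, the induced map $\bigoplus_{y'\in B(y)}K(y')\to A/\langle\iota\rangle$ is injective.
\item[\rm(c)] For each index $i$ and each character $\chi\ne\psi$ of $A_{n(i)}$, at most one tenth of the vertices $y\in V_i$ have $\chi\circ\alpha_y|_C$ equal to one of the $\chi_\sigma$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $A_n=\langle\iota\rangle\times\langle a_1,\dots,a_n\rangle$. Condition (a) determines the first component of $\alpha_y$. Choose the second components independently and uniformly.

If $n(y)=n$, the source in (b) has rank at most $7n^{1/5}$. Each nonzero element of it maps to zero with probability at most $2^{-n/2}$. There are at most $8n^4$ vertices of level $n$.

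Condition (c) holds for trivial $\chi$. Any other $\chi\neq\psi$ is nontrivial on $\langle a_1,\dots,a_n\rangle$, so the characters $\chi\circ\alpha_y|_C$ are independent and uniform. Each is one of the $\chi_\sigma$ with probability at most $\frac1{20}$. By Hoeffding's inequality, (c) fails for given $i$ and $\chi$ with probability at most $\exp(-|V_i|/200)$.

The total probability of failure is therefore at most
\[
\sum_{n\ge n_0}\Bigl(8n^4\,2^{7n^{1/5}-n/2}+2n\,2^{n+1}e^{-n^3/600}\Bigr)<1.\qedhere
\]
\end{proof}

Let $G$ be the countable group generated by the group $\Lambda$, all the tags, the set $S$, and symbols $g_y$ for the vertices $y$ of $Y$. The relations say that $z$ is central, that $g_{y_0}=1$, and that
\begin{equation}\label{relations}
s\,g_y=g_{y'}\lambda_e,\qquad k\,g_y=g_y\,\alpha_y(k),
\end{equation}
for each oriented edge $e$ from $y$ to $y'$ with label $s$, and each element $k$ of a tag of $y$. Killing $\Lambda$ and the tags gives a surjection $G\to H$ with $g_y\mapsto h_y$.

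Along one copy of $Y$ the tags are forced to commute and to satisfy many linear relations. The point of the next result is that tags of the same kind at a single vertex of the Cayley graph nevertheless remain free.

\begin{Proposition}\label{embed}
\begin{itemize}
\item[\rm(a)] The map $\Lambda\to G$ is injective.
\item[\rm(b)] For each $1\le m\le\infty$, the free product of the groups $K_t$ $(t\in\cT_m)$ embeds in $G$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\Gamma$ be a group with a central element $\zeta$. We describe a way to make $G$ act on $H\times\Gamma$.

\emph{Charts.} A \emph{chart} on a copy consists of a homomorphism $\phi\colon\Lambda\to\Gamma$ with $\phi(z)=\zeta$, and a function $\gamma$ from the vertices of $Y$ to $\Gamma$. The \emph{items} of a copy are its edges, and the pairs $(h,K)$ in which $h$ is one of its vertices and $K$ is a tag of the corresponding vertex $y\in Y$. A chart gives values to the items:
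\begin{itemize}
\item the edge corresponding to $e\colon y\to y'$ has value $\gamma(y')\phi(\lambda_e)\gamma(y)^{-1}\in\Gamma$;
\item the pair $(h,K)$ has as value the homomorphism $k\mapsto\gamma(y)\phi(\alpha_y(k))\gamma(y)^{-1}$.
\end{itemize}
Conjugating $\phi$ and right translating $\gamma$, we may assume $\gamma(y_0)=1$ without changing any value.

Suppose that each copy $c$ has such a chart $(\phi_c,\gamma_c)$, and that the charts agree on common items. Put
\[
\lambda(c,x)=(c,\phi_c(\lambda)x),\qquad g_y(c,x)=(h_yc,\gamma_c(y)x).
\]
Let $s$ send $(h,x)$ to $(sh,vx)$, where $v$ is the value of the edge from $h$ to $sh$. Let a tag $K$ act on $\{h\}\times\Gamma$ through the value of $(h,K)$. Then the relations of $G$ hold, and we have an action.

\emph{Local flexibility.} Consider values on the items of a subtree of $Y$. Conjugation by the product of the edge values along paths transports the images of the tags to one base vertex. Call the values \emph{commutative} if all these transported images commute. This does not depend on the base vertex. Values that come from a chart are commutative, because $A$ is abelian and normal in $\Lambda$.

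Conversely, \emph{any commutative values on a tree $B(y)$ come from a chart.} For $y'\in B(y)$, let $\mu(y')\in\Gamma$ and $\nu(y')\in\Lambda$ be the products, from right to left, of the edge values and of the voltages along the path from $y$ to $y'$. The transported values define a homomorphism from $\bigoplus_{y'\in B(y)}K(y')$ onto an elementary abelian $2$--subgroup of $\Gamma$. By Lemma~\ref{code}(b) it extends linearly to $\Delta/\langle\iota\rangle$. Sending $z$ to $\zeta$, we obtain $\phi\colon\Lambda\to\Gamma$ with abelian image. Put $\gamma(y')=\mu(y')\phi(\nu(y'))^{-1}$ on $B(y)$ and $\gamma=1$ elsewhere. This chart has the given edge values. It has the given values on pairs because $\phi(\nu(y'))$ commutes with $\phi(\alpha_{y'}(k))$.

\emph{The root.} For (a), take $\Gamma=\Lambda$ and $\zeta=z$. Let the root $O$ be a copy, with the chart $\phi=\mathrm{id}$, $\gamma=1$. For (b), let $\Gamma$ be the free product in question and $\zeta=1$. Let the root $O$ be a vertex, whose items are the pairs $(O,K)$ for all tags $K$. Give $(O,K_t)$ the inclusion $K_t\to\Gamma$ as its value when $t\in\cT_m$, and give the other pairs the trivial value. In both cases it suffices to extend the root values to compatible charts on all copies. For then the group $\Gamma$ acts through $G$ on one of the sets $\{h\}\times\Gamma$ by left translation, and so faithfully.

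\emph{The induction.} We proceed along the well-order. Let $Z\ne O$. Those items of $Z$ that already have values lie in $U_Z\subseteq B_Z$. Give all other items of $Z$ in $B_Z$ the trivial value. We claim that the values on $B_Z$ are now commutative. Granted this, they come from a chart on $Z$, which we use to give values to the remaining items of $Z$.

Consider a pair $(h,K)$ in $B_Z$ with nontrivial value, and let $Z'$ be the earliest copy of which it is an item. By construction, either $Z'=O$ or $h\notin B_{Z'}$. By Lemma~\ref{entrance}(a), $Z'$ therefore has smaller depth than $Z$. By Lemma~\ref{entrance}(c), $Z'$ is the same for all such pairs. If $Z'$ is a root vertex, there is only one such pair, since at most one $K_t$ with $t\in\cT_m$ is attached to a vertex of $Y$. Otherwise all these pairs lie in the connected subgraph $Z\cap Z'$ of $B_Z$. Their values, and the values of the edges of $Z\cap Z'$, come from the chart on $Z'$. In either case the claim follows.
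\end{proof}

\section{A spectral gap}\label{sec:gap}

We regard $\Lambda$ and the groups $K_t$ as subgroups of $G$. For a star $\sigma$ and a label $s$, put
\[
f_\sigma=\frac1{|C|}\sum_{k\in C}\chi_\sigma(k)k,\qquad f_s=\sum_{\sigma\ni s}f_\sigma .
\]
The $f_\sigma$ are mutually orthogonal projections in $\C G$, so $\sum_{s\in S_0}f_s\le d$. By \eqref{relations} and Lemma~\ref{code}(a), for $n=n(y)$ and each tag $K\neq C$ of $y$ we have
\begin{equation}\label{marks}
f_\sigma\,g_ye_n=\begin{cases}g_ye_n&\text{if }\sigma=\sigma(y),\\0&\text{otherwise,}\end{cases}\qquad\qquad e(K)\,g_ye_n=g_ye_n .
\end{equation}

\begin{Lemma}\label{orth}
If $y\neq y'$, then $e_{n(y)}g_y^{-1}g_{y'}e_{n(y')}=0$.
\end{Lemma}

\begin{proof}
Take a long reduced path from $y$ inside its layer. Its word cannot be read from $y'$. Let $w$ be the word of the longest initial segment that can. Reading $w$ from $y$ and from $y'$ leads, within their layers, to vertices $x$ and $x'$ with different stars. We have $wg_y=g_x$ and $wg_{y'}=g_{x'}$. By \eqref{marks} the product in question equals $e_{n(y)}g_x^{-1}f_{\sigma(x)}f_{\sigma(x')}g_{x'}e_{n(y')}=0$.
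\end{proof}

Thus the projections $E_y=g_ye_{n(y)}g_y^{-1}$ are mutually orthogonal, and the elements
\[
W_i=|V_i|^{-1/2}\sum_{y\in V_i}g_ye_{n(i)}\in\C G
\]
satisfy $W_i^*W_j=\delta_{ij}e_{n(i)}$. Together they define an isometry $W$ from $\bigoplus_ie_{n(i)}\ell^2(G)$ to $\ell^2(G)$.

Let $X$ be a matrix with uniformly bounded entries $X_{ij}\in e_{n(i)}\ell^1(\Lambda)e_{n(j)}$, and with a bounded number of nonzero entries in each row and column. Put
\[
\Phi(X)=WXW^*=\sum_{i,j}W_iX_{ij}W_j^*.
\]
This is a bounded operator on $\ell^2(G)$ that commutes with right translations, so it is convolution by a function. The map $\Phi$ preserves products and adjoints. Our idempotent will be $\Phi(M)$. The difficulty is to approximate it in norm by elements of $\C G$, and we begin with the projection $\Pi=WW^*$. Put
\[
T_s=f_{s^{-1}}\,s\,f_s,\qquad T=\frac1d\sum_{s\in S_0}T_s\in\C G .
\]

\begin{Proposition}\label{gap}
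For all $m\ge1$ we have $\on{T^m-\Pi}{2}\le2^{-m}$.
\end{Proposition}

\begin{proof}
The element $T$ is self-adjoint, and $TW_i=W_i$ by \eqref{relations} and \eqref{marks}. So it suffices to show that $|\langle T\xi,\xi\rangle|\le\frac12\|\xi\|^2$ when $W^*\xi=0$.

For $h\in H$, let $\xi_h$ be the restriction of $\xi$ to the preimage of $h$ in $G$. Convolution by elements of $\Lambda$ or of tags preserves the support conditions, and
\[
\langle T\xi,\xi\rangle=\frac1d\sum_{h\in H}\sum_{s\in S_0}\langle sf_s\xi_h,\,f_{s^{-1}}\xi_{sh}\rangle
\]
is a sum over oriented edges of the Cayley graph. Take any copy as the root. Every vertex and every edge is new in exactly one copy. By Lemma~\ref{entrance}(b), an edge that is new in $Z$ has one or two endpoints that are new in $Z$.

First consider the edges with exactly one new endpoint. Each vertex $h$ is the new endpoint of at most one of them. By Cauchy--Schwarz, they contribute at most
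\[
\frac2d\Bigl(\sum_h\|\xi_h\|^2\Bigr)^{1/2}\Bigl(\sum_h\sum_{s\in S_0}\|f_s\xi_h\|^2\Bigr)^{1/2}\le\frac{2}{\sqrt d}\|\xi\|^2\le\frac1{10}\|\xi\|^2 .
\]

We group the other edges by their copy $c$ and their layer $V_i$. Let $n=n(i)$. For $y\in V_i$ put $\eta(y)=g_y^{-1}\xi_{h_yc}$. Let $\eta^\circ(y)=\eta(y)$ if $h_yc$ is new in the copy $c$, and $\eta^\circ(y)=0$ otherwise. The contribution of $(c,i)$ is
\[
\frac1d\sum_{y\to y'}\bigl\langle(g_y^{-1}f_sg_y)\,\eta^\circ(y),\ (g_{y'}^{-1}f_{s^{-1}}g_{y'})\,\eta^\circ(y')\bigr\rangle,
\]
where the sum is over the oriented edges of the layer and $s$ is the label. The operators in parentheses lie in $\C A_n$. We may therefore treat separately the component $\eta^\circ_\chi$ for each character $\chi$ of $A_n$. On this component $g_y^{-1}f_\sigma g_y$ acts as $1$ if $\chi\circ\alpha_y|_C=\chi_\sigma$, and as $0$ otherwise.

Suppose that $\chi\ne\psi$. By Lemma~\ref{code}(c), only edges within one tenth of $V_i$ contribute. Apply \eqref{expand} to the restriction of the scalar function $\|\eta^\circ_\chi(y)\|$ to that subset. We find that the contribution has modulus at most $\frac15\sum_y\|\eta^\circ_\chi(y)\|^2$.

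For $\chi=\psi$ all the operators in parentheses act as $1$. Since $W_i^*\xi=0$, we have $\sum_y\eta_\psi(y)=0$. So $\sum_y\eta^\circ_\psi(y)$ is minus the sum of $\eta_\psi$ over the old vertices. These lie in the tree of Lemma~\ref{entrance}(a), so by Lemma~\ref{balls} they make up at most one tenth of $V_i$. Now \eqref{expand} and Cauchy--Schwarz bound the contribution by
\[
\frac1{10}\sum_{y\in V_i}\|\eta^\circ_\psi(y)\|^2+\frac1{10}\sum_{y\in V_i}\|E_y\xi_{h_yc}\|^2 .
\]

Finally we sum over $c$, $i$ and $\chi$. The terms $\|\eta^\circ_\chi(y)\|^2$ add up to $\|\xi\|^2$. The terms $\|E_y\xi_{h_yc}\|^2$ add up to $\sum_y\|E_y\xi\|^2\le\|\xi\|^2$. Hence $|\langle T\xi,\xi\rangle|\le(\frac1{10}+\frac15+\frac1{10})\|\xi\|^2$.
\end{proof}

\section{Estimates on $\ell^p$}\label{sec:lp}

For $q$ close to $1$ we have no useful bound on $\on{T^m}{q}$. The tags of the second and third kinds allow us to replace $T^m$ by approximants that are bounded on every $\ell^q$.

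\begin{Lemma}\label{partial}
For each $1<q<\infty$ there is a constant $c(q)$ such that
\[
\on{\Phi(X)}{q}\le c(q)\max_{i,j}\on{X_{ij}}{1}
\]
for every matrix $X$ as above that is supported on finitely many admissible pairs.
\end{Lemma}

\begin{proof}
For $y\in V_i$ and $y'\in V_j$ put $x_{yy'}=(|V_i||V_j|)^{-1/2}g_yX_{ij}g_{y'}^{-1}$. By \eqref{marks},
\[
\Phi(X)=\sum_{y,y'}e(K_y)\,x_{yy'}\,e(K_{y'}).
\]
For admissible pairs, $|V_i|/|V_j|$ is bounded above and below. So the row and column sums of $(\on{x_{yy'}}{1})$ are $O(\max\on{X_{ij}}{1})$. The groups $K_y$ generate their free product by Proposition~\ref{embed}(b), and
\[
\sum_y|K_y|^{-1/q^*}\le\sum_n8n^4\,2^{-\lfloor n^{1/10}\rfloor/q^*}<\infty.
\]
Now apply Lemma~\ref{free}(b).
\end{proof}

Let $m$ be finite and $t\in\cT_m$. We write $w\in t$ when the word $w$ is in the domain of $t$, and put
\[
r_t=e(K_t)\prod_{w\in t}w^{-1}f_{t(w)}w,\qquad R_m=\sum_{t\in\cT_m}r_t .
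\]
Let $y$ be a vertex to which $K_t$ is attached. Conjugation by $g_y$ carries all the factors of $r_t$ into $\C A$, so they commute. Hence $r_t$ is a projection, with $\on{r_t}{1}\le1$. By \eqref{marks} it fixes $g_ye_{n(y)}$. Two different patterns take different values on some common word, so the $r_t$ are mutually orthogonal. Thus $R_m$ is a projection in $\C G$, and
\begin{equation}\label{Rfix}
R_mW_i=W_i\qquad\text{when }n(i)\ge n_m .
\end{equation}

\begin{Lemma}\label{dressed}
If $q^*\le m$, then $\on{R_m}{q}\le2$ and $\on{R_mT^mR_m}{q}\le2$.
\end{Lemma}

\begin{proof}
For a word $w=s_m\cdots s_1$ in $S_0$, let $T_w=T_{s_m}\cdots T_{s_1}$ and $R_w=\sum_{t\ni w}r_t$. For $v\in t$ we have $vr_t=f_{t(v)}vr_t$. Applying the factors of $T_w$ one at a time, we see that $T_wr_t=wr_t$ if $w\in t$, and $T_wr_t=0$ otherwise. Since $T_w^*=T_{w^{-1}}$, there is a corresponding rule for $r_tT_w$. Therefore
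\[
R_mT^mR_m=d^{-m}\sum_wR_{w^{-1}}\,w\,R_w .
\]

Take the sets $\Omega_t$ $(t\in\cT_m)$ given by Proposition~\ref{embed}(b) and Lemma~\ref{free}(a). As $r_t=e(K_t)r_te(K_t)$, the operator $r_t-\Omega_tr_t\Omega_t$ has norm at most $2\kappa_m^{-1/m}$ on $\ell^q(G)$. Any sum of operators $\Omega_tr_t\Omega_t$ over distinct $t$ is a contraction, because the $\Omega_t$ are disjoint. With \eqref{kappa} this gives the bound for $R_m$.

In the same way, $R_w$ is within $\frac13|S|^{-m}$ of the contraction $\tilde R_w=\sum_{t\ni w}\Omega_tr_t\Omega_t$. Replacing each $R_w$ by $\tilde R_w$ therefore changes the sum above by an operator of norm at most $1$. Let $\Omega_w=\bigcup_{t\ni w}\Omega_t$. A pattern has exactly $d^m$ words of length $m$ in its domain, so each point of $G$ lies in at most $d^m$ of the sets $\Omega_w$. For $\xi\in\ell^q(G)$ and $\eta\in\ell^{q'}(G)$, H\"older's inequality gives
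\[
d^{-m}\sum_w\bigl|\langle\tilde R_{w^{-1}}w\tilde R_w\xi,\eta\rangle\bigr|\le d^{-m}\sum_w\|\Omega_w\xi\|_q\,\|\Omega_{w^{-1}}\eta\|_{q'}\le\|\xi\|_q\|\eta\|_{q'} .\qedhere
\]
\end{proof}

\begin{Proposition}\label{Pi}
$\Pi\in\PF(G)$.
\end{Proposition}

\begin{proof}
Let $\Pi_m=\sum_{n(i)<n_m}W_iW_i^*$, and put
\[
x_m=R_mT^mR_m-R_m\Pi_mR_m+\Pi_m\in\C G .
\]
By \eqref{Rfix} we have $R_m(\Pi-\Pi_m)R_m=\Pi-\Pi_m$. Hence $x_m-\Pi=R_m(T^m-\Pi)R_m$, and $\on{x_m-\Pi}{2}\le2^{-m}$ by Proposition~\ref{gap}. For each $q$, Lemmas~\ref{partial} and~\ref{dressed} give $\on{x_m}{q}\le2+5c(q)$ for all $m\ge q^*$. So Lemma~\ref{interp} applies.
\end{proof}

\section{Proof of Theorem~\ref{main} and an application}\label{sec:pf1}

We need a version of the embedding theorem of Higman, Neumann and Neumann \cite{HNN} that keeps an element central.

\begin{Lemma}\label{hnn}
A countable group $G$ with a central element $z$ of infinite order embeds in a two-generator group in which $z$ is still central.
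\end{Lemma}

\begin{proof}
List $G$ as $x_0=1,x_1,x_2,\dots$, and amalgamate $G$ with $\langle z\rangle\times F(a,b)$ along $\langle z\rangle$. Modulo $z$, each of the families $b^{-i}ab^i$ and $x_ia^{-i}ba^i$ $(i\ge0)$ freely generates a free group. So we may form the HNN extension whose stable letter $t$ commutes with $z$ and conjugates the first family to the second. It is generated by $a$ and $t$, and $z$ is central in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G$ be the group of Section~\ref{sec:group}, and let $P=\Phi(M)$. By Proposition~\ref{model}(c) this is a projection on $\ell^2(G)$. By Proposition~\ref{embed}(a), $z$ has infinite order.

The weight of a link depends only on its label $s$; call it $w_s$. Put
\[
D=\sum_sw_s\,s\,f_s\in\C G,
\]
where $s$ runs over the labels of links with their given direction. Let $y\in V_j$. If a link $e$ runs from $y$ to $y'\in V_i$, then \eqref{marks}, \eqref{relations} and \eqref{corner} give
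\[
Dg_ye_{n(j)}=w_e\,g_{y'}e_{n(i)}\lambda_ee_{n(j)}.
\]
If no link starts at $y$, then $Dg_ye_{n(j)}=0$. By Lemma~\ref{orth} it follows that $W_i^*DW_j=L'_{ij}$ for all $i,j$. Hence
\[
\Phi(L')=\Pi D\Pi,
\]
which lies in $\PF(G)$ by Proposition~\ref{Pi}.

Next let $X_N$ be the restriction of $L-L'$ to the pairs with $n(i)<N$. Then $\Phi(X_N)\in\ell^1(G)$. Lemma~\ref{sample} shows that $\on{\Phi(L-L')-\Phi(X_N)}{2}=O(N^{-1/2})$, and Lemma~\ref{partial} shows that $\on{\Phi(X_N)}{q}\le c(q)(c_0+c_1)$. So $\Phi(L-L')\in\PF(G)$ by Lemma~\ref{interp}. Therefore $\Phi(L)$ and $P=\Phi(L)+\Phi(L)^*$ lie in $\PF(G)$. This proves (a).

For (b), expand $\tau_{z^k}(P)=\langle MW^*\delta_1,W^*\delta_{z^k}\rangle$ as an absolutely convergent sum over pairs of indices. The trace property gives
\[
\tau_{z^k}(P)=\sum_{i,j}\tau_{z^k}(W_iM_{ij}W_j^*)=\sum_{i,j}\tau_{z^k}(M_{ij}W_j^*W_i)=\sum_i\tau_{z^k}(M_{ii}).
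\]
Since $\Lambda$ embeds in $G$, the last sum may be computed in $\Lambda$. By Proposition~\ref{model}(d) it is $\hat F(k)$. For odd $k$,
\[
\hat F(k)=2^{-n_0-1}\int_{-1/2}^{1/2}|\theta|\,e^{-2\pi ik\theta}\,d\theta=-\frac{2^{-n_0-1}}{\pi^2k^2}.
\]
Finally, by Lemma~\ref{hnn} we may enlarge $G$ to a two-generator group.
\end{proof}

Let $w$ be a central element of infinite order in a group. For a $K_0$--class $x$, consider the Fourier series $\sum_k\tau_{w^k}(x)e^{2\pi ik\theta}$. Over $\ell^1$ it is constant, by Theorem~\ref{l1}. For $p>1$ no constraint of this kind survives.

\begin{Corollary}
There is a two-generator group $G'$ with a central element $w$ of infinite order such that these series, for $x\in K_0(\PF(G'))$, include a uniformly dense set of real continuous functions on the circle.
\end{Corollary}

\begin{proof}
For $k,m\ge1$ let
\[
G_{k,m}=\bigl(G\times\langle w\rangle\times\langle u\mid u^m\rangle\bigr)/\langle z^{-1}w^ku\rangle .
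\]
Both $G$ and $\langle w\rangle\times\langle u\rangle$ embed in this group, and they meet in $\langle z\rangle$. Let $e\in\C\langle u\rangle$ be the minimal projection on which $u$ acts as $e^{2\pi ia/m}$. Then $Pe$ is an idempotent in $\PF(G_{k,m})$, and its series is $\frac1mF(k\theta+a/m)$.

Amalgamate all the groups $G_{k,m}$ along $\langle w\rangle$ and apply Lemma~\ref{hnn} to obtain $G'$. The series of classes over $G'$ include the rational span of the functions $F(k\theta+r)$ with $k\ge1$ and $r\in\Q$. The closure of this span is a translation invariant real subspace. Since $\hat F(0)$ and $\hat F(1)$ are nonzero, it contains all real trigonometric polynomials.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{sec:pf2}

If $p=1$, then (b) and (c) follow from Theorem~\ref{l1}, and (d) is trivial. Suppose that $p>1$, and take $G$ and $P$ from Theorem~\ref{main}. The class $[P]\in K_0(\PF_p(G))$ has nonzero trace at each of the one-element classes $\{z^k\}$ with $k$ odd. So (b) and (c) fail. By Theorem~\ref{l1}, $\tau_z$ vanishes on the image of $K_0(\ell^1(G))$. No nonzero multiple of $[P]$ lies in that image, and (d) fails too.\hfill$\square$

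\begin{rem}
Our group has elements of order two, and we do not claim that it is finitely presented. The torsion is used in an essential way: the projections $e_n$ have $\ell^1$ norm one and arbitrarily small trace. The method therefore does not decide whether Theorem~\ref{main} holds for some torsion-free group. Nor does it decide whether the failure of the Kadison--Kaplansky conjecture found in \cite{OAI4} persists in $\PF_p(G)$ for $p$ arbitrarily close to $1$.
\end{rem}

\end{document}
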